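\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\Leb}{\mathcal{L}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Erd\H{o}s similarity conjecture for sums of two sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 28A75; Secondary: 28A80, 60C05.}

\begin{abstract}
We prove that for any two infinite sets $A,B\subset\R$, some set of positive measure contains no affine copy of $A+B$. J.~Bourgain proved the corresponding statement for three summands in 1987. Our result holds in every dimension, has a quantitative version for finite sets, and allows the two summands to be deformed by unrelated bi-Lipschitz maps. The avoiding set is built from linear phases whose frequency depends on the position. The frequencies work for all deformations at once; for the quantitative bound we choose them at random, adapting a net argument of P.~Shmerkin and V.~Suomala on Cantor maximal operators.
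\end{abstract}

\maketitle

\section{Introduction}

\subsection{Universal sets}

A familiar consequence of the Lebesgue density theorem, going back to Steinhaus, is that a set of positive measure contains a similar copy of any given finite set. Call $X\subset\R$ \emph{universal} if every measurable set of positive measure contains $x+tX$ for some $x\in\R$ and $t\neq0$. In $\R^d$ we use the same definition, with an invertible linear map in place of $t$. Erd\H{o}s \cite{Erdos} conjectured that no infinite subset of $\R$ is universal; see the surveys \cite{Svetic,JLM}.

Falconer \cite{Falconer} and Eigen \cite{Eigen} verified the conjecture for decreasing null sequences with $a_{n+1}/a_n\to1$. Their results, like most later ones, require the set to have many points at nearby scales. Bourgain discovered that additive structure can replace any assumption of this kind.

\begin{thm}[\cite{Bourgain}]\label{thm:Bourgain}
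If $A_1,A_2,A_3\subset\R$ are infinite, then $A_1+A_2+A_3$ is not universal.
\end{thm}

This raises the question of whether two summands are enough. Some double sums, such as $\{2^{-n}\}+\{2^{-n}\}$, can be treated by Bourgain's method or by that of Kolountzakis \cite{Kolountzakis}. The latter applies to sets with arbitrarily large $n$-point subsets whose smallest gap, relative to the diameter, is $e^{-o(n)}$. More recently, sums with a geometric summand were treated in \cite{Geometric}, and OpenAI \cite{OpenAI} proved that the sequence $\{2^{-n}\}$ is itself not universal. All of these results restrict the decay of at least one summand. We know of no earlier result covering two arbitrary summands, or even the set $\{2^{-2^n}\}+\{2^{-2^n}\}$.

In this article we answer the question for all pairs of infinite sets. We will in fact avoid many more copies of $A+B$ than the affine ones, since we only use the distances within each summand up to a bounded factor. The following variant of the Hilbert cube lemma shows that some such control is necessary. We write $\Leb$ for Lebesgue measure.

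\begin{lemma}\label{lem:sharpness}
Let $r_n=\exp(-3^n)$, and let $E\subset[0,1]$ be compact with $\Leb(E)>0$. There are $x\in E$ and numbers $v_n=r_n^{1+o(1)}$ such that $x+\sum_{n\in I}v_n\in E$ for all finite $I\subset\N$.
\end{lemma}

\begin{proof}
Let $X\subset[0,1]$ be compact of measure $\mu>0$, and let $0<r<1$. Splitting $[0,1]$ into at most $2/r$ intervals of length at most $r$ and using Cauchy--Schwarz, we get
\[
\int_0^r\Leb(X\cap(X-v))\,dv\ge\mu^2r/4 .
\]
The range $v\le\mu r/8$ contributes at most $\mu^2r/8$. Hence $\Leb(X\cap(X-v))\ge\mu^2/8$ for some $v\in[\mu r/8,r]$.

Starting from $X_0=E$, we obtain compact sets $X_n=X_{n-1}\cap(X_{n-1}-v_n)$ with $\Leb(X_n)\ge8(\Leb(E)/8)^{2^n}$ and $e^{-O(2^n)}r_n\le v_n\le r_n$. Any $x\in\bigcap_nX_n$ has the required property.
\end{proof}

In particular, for $A=\{r_{2n}\}$ and $B=\{r_{2n+1}\}$, it is impossible to avoid all sums in which each element $r$ of a summand has been replaced by $r^{1+o(1)}$.

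\subsection{Deformed sums and periodic sets}

Throughout, $|\cdot|$ is the maximum norm on $\R^d$, and diameters refer to it. Let $L\ge1$. A vector $v\in\R^d$ has \emph{size} $r$ if
\[
r/L\le|v|\le Lr .
\]
A map $\phi\colon A\to\R^d$ is \emph{$L$-bi-Lipschitz} if $\phi(a)-\phi(a')$ has size $|a-a'|$ for all $a\ne a'$ in $A$. It is \emph{bi-Lipschitz} if this holds for some $L$. By a \emph{deformation} of $A+B$ we mean a set
\[
\phi(A)+\psi(B),
\]
where $\phi\colon A\to\R^d$ and $\psi\colon B\to\R^d$ are bi-Lipschitz. If both maps are $L$-bi-Lipschitz, we speak of an \emph{$L$-deformation}. Every invertible affine image of $A+B$ is a deformation, and so is $x+sA+tB$ for $s,t\neq0$.

A set $H\subset\R^d$ is \emph{periodic} if $H+\Z^d=H$. In that case we write $\dens H=\Leb(H\cap[0,1]^d)$.

\subsection{Main result}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $A,B\subset\R^d$ be infinite and let $\eta>0$. There is a compact set $E\subset[0,1]^d$ with $\Leb(E)\ge1-\eta$ that contains no deformation of $A+B$. In particular, $A+B$ is not universal.
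\end{thm}

It comes from a statement about finite sets, in which the bound depends only on the number of points and not on their spacing.

\begin{thm}\label{thm:finite}
Let $n$ be sufficiently large in terms of $d$ and $L$. Suppose that each of $A,B\subset\R^d$ has diameter at most $1$ and at least $n$ points. Then there is an open periodic set $H$ that meets every $L$-deformation of $A+B$ and satisfies
\[
\dens H\le20(\log\log n)^{-1/3}.
\]
\end{thm}

\begin{rem}
Theorem \ref{thm:main} fails if one summand is finite. Feng, Lai and Xiong \cite{FLX} showed that if $A=\{a_n\}$ is a positive sequence with $\limsup a_{n+1}/a_n<1$, then every subset of $\R$ of positive measure contains a bi-Lipschitz image of $A$. If $B$ is finite and $\Leb(E)>0$, we can apply this to $\bigcap_{b\in B}(E-tb)$ for a small $t>0$, and find $\phi(A)+tB\subset E$. Lemma \ref{lem:sharpness} shows that there is also little room to enlarge the class of maps.
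\end{rem}

\begin{rem}
The random choice of frequencies, which gives the rate in Theorem \ref{thm:finite}, is modelled on \cite{SS}. To control a supremum over dilations, Shmerkin and Suomala treat the dilations of different factors as unrelated parameters. For fixed parameters, they expose their random set one scale at a time and obtain a very small probability of failure. A net and a Lipschitz bound then cover all parameters. Lemma \ref{lem:frequencies} follows the last two steps. It also resembles the first in having unrelated parameters, which is why bi-Lipschitz maps cost us nothing. In our setting the parameters range over a torus, and the size of the net does not depend on the scales present in $A$ and $B$.
\end{rem}

\begin{rem}
Using frequencies adapted to the scales of the pattern goes back to \cite{Bourgain}. Adding the exceptional base points to the hitting set is a standard step, see \cite{Kolountzakis}. We also do not claim the device in Lemma \ref{lem:labels} as original. Choosing among several tests by the first marked block of digits, and repeating until no block is marked, is modelled on our recollection of the construction in \cite{OpenAI}. We use no result from that paper. What we add is the combination of this device with linear phases, together with an ordering of the scales that makes the number of repetitions irrelevant.
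\end{rem}

Here are two consequences of Theorem \ref{thm:finite}.

\begin{enumerate}
\item A set $X\subset\R^d$ that contains sums $A_n+B_n$ with $\#A_n,\#B_n\to\infty$ is not universal. To see this, we may assume that $X$ is bounded, and then that $\diam X\le1$, so that all $A_n$ and $B_n$ have diameter at most $1$. For each $L\in\N$, a sufficiently large $n$ gives an open periodic set of density at most $2^{-L-1}$ meeting all $L$-deformations of $A_n+B_n$. The complement of the union of these sets has positive measure and contains no invertible affine image of $X$.

\item If $A,B\subset\R^d$ are nonempty compact perfect sets, then there is a set of \emph{full} measure containing no deformation of $A+B$. Indeed, fix countable bases for the topologies of $A$ and $B$, consisting of nonempty sets of diameter at most $1$. These sets are infinite. Apply Theorem \ref{thm:finite} to each pair of basic sets and each $L\in\N$, with summable densities, and take the union. For each $m$ this gives an open periodic $G_m$ with $\dens G_m\le1/m$ such that
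\[
\{(a,b)\in A\times B:\phi(a)+\psi(b)\in G_m\}
\]
is open and dense for all bi-Lipschitz $\phi,\psi$. By Baire's theorem, the null set $\bigcap_mG_m$ meets every deformation. See \cite{SY} for earlier work on avoiding Cantor sets by sets of full measure.
\end{enumerate}

\section{Reduction of the main theorem to a hitting estimate}

\subsection{From finite sets to infinite sets}

We first deduce Theorem \ref{thm:main} from Theorem \ref{thm:finite}. If $A$ or $B$ is unbounded, then so is every deformation of $A+B$, and we can take $E=[0,1]^d$. Otherwise, we may pass to infinite subsets and assume that $A$ and $B$ have diameter at most $1$.

For each $L\in\N$, Theorem \ref{thm:finite} with $n$ large gives an open periodic set $H^{(L)}$ of density at most $2^{-L}\eta$ that meets every $L$-deformation of $A+B$. The set $E=[0,1]^d\setminus\bigcup_LH^{(L)}$ is as required.

\subsection{Reduction of the finite case to lacunary grids}

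Theorem \ref{thm:finite} will follow from the next estimate, in which only the sizes of the vectors are prescribed.

\begin{thm}\label{thm:grid}
Let $\e>0$ be sufficiently small in terms of $d$ and $L$. There are integers $2\le N,R\le\exp(\e^{-3})$ with the following property. Suppose that $r_1,\dots,r_{2N}>0$ satisfy
\begin{equation}\label{eq:lacunary}
r_1\le1/R,\qquad r_{i+1}\le r_i/R\quad(1\le i<2N).
\end{equation}
Then there is an open periodic set $H$ with $\dens H\le10\e$ such that, for every $x\in\R^d$ and all vectors $v_1,\dots,v_{2N}$ with $v_i$ of size $r_i$, the set $H$ contains $x$ or one of the points
\[
x+v_i+v_j,\qquad 1\le i\le N<j\le2N .
\]
\end{thm}

We prove this in Section \ref{sec:proof}. To apply it, we need to find lacunary distances in an arbitrary large set.

\begin{lemma}\label{lem:chain}
Let $R,m\in\N$, and let $F\subset\R^d$ be finite with $\diam F\le1$ and $\#F\ge2(2R)^{dm}$. There are $a_0,\dots,a_m\in F$ such that the numbers $r_i=|a_i-a_0|$, $1\le i\le m$, are positive and satisfy $r_1\le1/R$ and $r_{i+1}\le r_i/R$.
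\end{lemma}

\begin{proof}
A set of diameter $\Delta$ is covered by $(2R)^d$ cubes of side $\Delta/(2R)$. We can therefore choose $F=F_0\supset F_1\supset\dots\supset F_m$ with
\[
\diam F_{i+1}\le\frac{\diam F_i}{2R},\qquad \#F_{i+1}\ge\frac{\#F_i}{(2R)^{d}} .
\]
Since $\#F_m\ge2$, all these diameters are positive. Fix $a_0\in F_m$. For $1\le i\le m$, choose $a_i\in F_i$ with $|a_i-a_0|\ge\frac12\diam F_i$. Then $r_1\le\diam F_1\le1/R$ and $r_{i+1}\le\diam F_{i+1}\le r_i/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite} (assuming Theorem \ref{thm:grid})]
We may assume that $\#A=\#B=n$. Let $\e=2(\log\log n)^{-1/3}$. The integers in Theorem \ref{thm:grid} satisfy $N,R\le(\log n)^{1/8}$, so $2(2R)^{2dN}\le n$ when $n$ is large. Lemma \ref{lem:chain} with $m=2N$ gives points $a_0,\dots,a_{2N}\in A$ and $b_0,\dots,b_{2N}\in B$. Interchanging $A$ and $B$ if necessary, we may assume that $|a_N-a_0|\ge|b_N-b_0|$. Then the numbers
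\[
r_i=|a_i-a_0|\quad(i\le N),\qquad r_j=|b_j-b_0|\quad(j>N)
\]
satisfy \eqref{eq:lacunary}. Let $H$ be the set given by Theorem \ref{thm:grid}.

Given $L$-bi-Lipschitz maps $\phi$ and $\psi$, put
\[
x=\phi(a_0)+\psi(b_0),\qquad v_i=\phi(a_i)-\phi(a_0),\qquad v_j=\psi(b_j)-\psi(b_0)
\]
for $i\le N<j$. These vectors have the prescribed sizes. Both $x$ and $x+v_i+v_j=\phi(a_i)+\psi(b_j)$ belong to $\phi(A)+\psi(B)$, so this set meets $H$.
\end{proof}

\section{Proof of Theorem \ref{thm:grid}}\label{sec:proof}

\subsection{Outline of proof}

Consider the set of $y$ for which $\lambda\cdot y$ is within $O(\e)$ of an integer. It has density $O(\e)$. If the phases $\lambda\cdot w_1,\dots,\lambda\cdot w_k$ are $O(\e)$-dense modulo $1$, then it meets $y+\{w_1,\dots,w_k\}$ for \emph{every} $y$. We only know the sizes of the $w_l$, so we cannot expect one frequency to work in all cases. However, there is a list of $M$ frequencies one of which always works, and $M$ does not depend on the sizes.

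The union of the $M$ corresponding sets is too large. We therefore use only one frequency at each point $y$, selected by a label that depends on the coarse digits of $y$. The vectors $v_i$ with $i\le N$ are used to reach $M$ points carrying all $M$ labels, and the vectors $v_j$ with $j>N$ play the role of the $w_l$.

A block of $M$ scales achieves this only for a small proportion of base points $x$. To cover most $x$, we use a large number $D$ of blocks. Each block produces its own label, and we add up the resulting $D$ frequencies. This creates the main difficulty: a move at a scale in block $s$ changes the labels of all later blocks in a way that we cannot control. We resolve it by pairing \emph{later} blocks with \emph{longer} vectors $v_j$, and hence with lower frequencies. The uncontrolled frequencies are then too low to detect the vectors paired with block $s$. The frequencies from earlier blocks do detect these vectors, but their contribution is the same at all $M$ points, and we can treat it as one more parameter.

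\subsection{Notation and setup}

We write $[n]=\{1,\dots,n\}$ and $\T=\R/\Z$. The distance from $y$ to $\Z$ or $\Z^d$ is denoted by $\|y\|$. The constants implied by $\lesssim$ depend only on $d$ and $L$. A \emph{power of two} means a number $2^h$ with $h\in\Z$.

Let $\kappa$ be the largest power of two not exceeding $1/(32L^2)$, and set
\begin{gather*}
P=\lceil2L^2/\e\rceil,\qquad k=\lceil P\log(4/\e)\rceil,\qquad M=\lceil\e^{-5/2}\rceil,\\
D=\lceil(2\kappa)^{-dM}\log(1/\e)\rceil,\qquad N=DM,\qquad R=\lceil4dN/\e\rceil .
\end{gather*}
For small $\e$ we have $P\le k\le M$ and $1/\kappa\le N\le R\le\exp(\e^{-3})$.

Fix $r_1,\dots,r_{2N}$ satisfying \eqref{eq:lacunary}. For $i\le N<j$, let $p_i$ and $q_j$ be the powers of two with
\[
4Lr_i\le p_i<8Lr_i,\qquad Lr_j/\e\le q_j<2Lr_j/\e .
\]
Since $p_{i+1}/p_i\le2/R$ and $q_{N+1}/p_N\le1/(2\e R)$, we have
\begin{equation}\label{eq:periods}
p_1\le1,\qquad p_{i+1}\le\kappa p_i,\qquad q_j\le q_{N+1}\le\kappa p_N .
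\end{equation}

For $s\in[D]$, $c\in[M]$ and $l\in[k]$, define the indices
\[
i(s,c)=(s-1)M+c\in[N],\qquad j(s,l)=N+(D-s)k+l\in(N,2N].
\]
Note that $i(s,c)$ increases with $s$, while $j(s,l)$ decreases with $s$.

For $i\le N$, let $u_i(y)=\|y/p_i\|$. The \emph{label} $c_s(y)\in[M]$ is the least $c$ such that $u_{i(s,c)}(y)>2\kappa$. If there is no such $c$, we put $c_s(y)=M$. The labels are periodic. They are constant on each open dyadic cube of side $\kappa p_N$, because each set $\{u_i\le2\kappa\}$ is a union of closed dyadic cubes of that side. We will need two exceptional sets:
\begin{align*}
H_1&=\{y:\text{for every }s\in[D]\text{ there is }c\in[M]\text{ with }u_{i(s,c)}(y)>\kappa\},\\
H_2&=\{y:|u_i(y)-2\kappa|<1/R\text{ for some }i\in[N]\}.
\end{align*}

Finally, let $\Theta$ be the set of all tuples $\theta$ consisting of elements $\beta_l\in\T$ for $l\in[k]$ and $\theta_{l,l'}\in\T^d$ for $1\le l\le l'\le k$, subject only to
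\begin{equation}\label{eq:diagonal}
\frac{\e}{2L^2}\le\|\theta_{l,l}\|\le\e\qquad(l\in[k]).
\end{equation}
For $m=(m_1,\dots,m_k)\in([P]^d)^k$ and $\theta\in\Theta$, put
\[
X_l(m,\theta)=\beta_l+\sum_{l'=l}^km_{l'}\cdot\theta_{l,l'}\in\T .
\]

\subsection{The key lemmas}

The first lemma provides the frequencies, and the second describes the labels.

\begin{lemma}\label{lem:frequencies}
There are $m^1,\dots,m^M\in([P]^d)^k$ with the following property. For every $\theta\in\Theta$ there is $c\in[M]$ such that $\{X_l(m^c,\theta):l\in[k]\}$ meets every closed arc of length $4\e$.
\end{lemma}

\begin{lemma}\label{lem:labels}
The following statements hold.
\begin{enumerate}[\rm(a)]
\item The sets $H_1$ and $H_2$ are open and periodic, and each has density at most $\e$.
\item For every $x\notin H_1\cup H_2$ there is $s\in[D]$ such that, for all $c\in[M]$ and all $v$ of size $r_{i(s,c)}$,
\[
c_s(x+v)=c,\qquad c_{s'}(x+v)=c_{s'}(x)\quad(s'<s).
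\]
\item If $z\notin H_2$ and $v$ has size $r_j$ for some $j>N$, then $c_s(z-v)=c_s(z)$ for all $s\in[D]$.
\end{enumerate}
\end{lemma}

In our application the entries of $\theta$ will be related to one another through the vectors $v_j$ and the scales $q_j$. Lemma \ref{lem:frequencies} ignores these relations, and this is why $M$ can be chosen before the scales and before $D$. We now deduce the theorem, and prove the lemmas afterwards.

\begin{proof}[Proof of Theorem \ref{thm:grid} (assuming Lemmas \ref{lem:frequencies} and \ref{lem:labels})]
With $m^1,\dots,m^M$ as in Lemma \ref{lem:frequencies}, define
\begin{equation}\label{eq:lambda}
\lambda(y)=\sum_{s=1}^D\sum_{l=1}^k\frac{m_l^{c_s(y)}}{q_{j(s,l)}},\qquad
H_3=\{y:\|\lambda(y)\cdot y\|<4\e\},
\end{equation}
and let $H=H_1\cup H_2\cup H_3$.

By \eqref{eq:periods}, each coordinate of $\lambda(y)$ is a positive integer multiple of $1/q_{N+1}$. In particular $\lambda(y)\in\Z^d$, so $H_3$ is periodic. On an open dyadic cube of side $\kappa p_N$ the function $\lambda$ is constant, and the side of the cube is an integer multiple of $q_{N+1}$. Hence $\lambda(y)\cdot y$ is uniformly distributed modulo $1$ on each such cube, and $\dens H_3=8\e$. Together with Lemma \ref{lem:labels}(a), this gives $\dens H\le10\e$. The function $\lambda$ is constant near every point outside $H_2$, so $H_2\cup H_3$ is open. Thus $H$ is open.

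Now let $x$ and $v_1,\dots,v_{2N}$ be as in the theorem. We may assume that $x\notin H$. Take $s$ from Lemma \ref{lem:labels}(b), and put
\[
y_c=x+v_{i(s,c)},\qquad w_l=v_{j(s,l)}\qquad(c\in[M],\ l\in[k]).
\]
If some $y_c+w_l$ lies in $H_2$, we are done. Otherwise, Lemma \ref{lem:labels}(c) gives
\begin{equation}\label{eq:stable}
\lambda(y_c+w_l)=\lambda(y_c)\qquad(c\in[M],\ l\in[k]).
\end{equation}

We compute $\lambda(y_c)\cdot w_l$ by sorting the terms of \eqref{eq:lambda}, now indexed by $(s',l')$, into three groups.

The terms with $s'<s$ do not depend on $c$, since $c_{s'}(y_c)=c_{s'}(x)$. They contribute
\[
\beta_l:=\sum_{s'<s}\sum_{l'=1}^k\frac{m_{l'}^{c_{s'}(x)}\cdot w_l}{q_{j(s',l')}} .
\]

Since $c_s(y_c)=c$, the terms with $s'=s$ and $l'\ge l$ contribute
\[
\sum_{l'=l}^km_{l'}^c\cdot\theta_{l,l'},\qquad\text{where }\theta_{l,l'}:=\frac{w_l}{q_{j(s,l')}} .
\]
As $w_l$ has size $r_{j(s,l)}$, the definition of $q_{j(s,l)}$ gives \eqref{eq:diagonal}. Reducing modulo $1$, we obtain a tuple $\theta\in\Theta$ that does not depend on $c$.

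The remaining terms have $s'>s$, or else $s'=s$ and $l'<l$. In both cases $j(s',l')<j(s,l)$. Whatever the labels are, the total contribution of these terms has absolute value at most
\[
\sum_{N<j<j(s,l)}\frac{dP|w_l|}{q_j}\le dP\e\sum_{N<j<j(s,l)}\frac{r_{j(s,l)}}{r_j}\le\frac{2dP\e}{R}\le\e .
\]

We have shown that
\begin{equation}\label{eq:phase}
\|\lambda(y_c)\cdot w_l-X_l(m^c,\theta)\|\le\e\qquad(c\in[M],\ l\in[k]).
\end{equation}
Let $c$ be the index that Lemma \ref{lem:frequencies} provides for this $\theta$. There is $l$ such that $X_l(m^c,\theta)$ lies in the closed arc of length $4\e$ centred at $-\lambda(y_c)\cdot y_c$. By \eqref{eq:stable} and \eqref{eq:phase},
\[
\|\lambda(y_c+w_l)\cdot(y_c+w_l)\|=\|\lambda(y_c)\cdot y_c+\lambda(y_c)\cdot w_l\|\le3\e .
\]
Therefore $x+v_{i(s,c)}+v_{j(s,l)}\in H_3$.
\end{proof}

\subsection{Proof of Lemmas \ref{lem:frequencies} and \ref{lem:labels}}

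\begin{proof}[Proof of Lemma \ref{lem:frequencies}]
We first fix $\theta\in\Theta$ and a closed arc $I$ of length $\e$. Let $m$ be uniformly distributed in $([P]^d)^k$, and expose its entries in the order $m_k,m_{k-1},\dots,m_1$. The point $X_l=X_l(m,\theta)$ is determined by $m_k,\dots,m_l$.

Condition on $m_k,\dots,m_{l+1}$, and on all coordinates of $m_l$ except one at which $\theta_{l,l}$ attains its norm. Then $X_l=\gamma+h\tau$, where $\gamma\in\T$ and $\tau\in\R$ are fixed and $h$ is uniform in $[P]$. By \eqref{eq:diagonal} we can take $1/P\le|\tau|\le\e$. The points $\gamma+h\tau$, $h\in[P]$, leave no gap longer than $|\tau|$ in $\T$, so at least one of them lies in $I$. Thus
\[
\mathbb{P}(X_l\in I\mid m_k,\dots,m_{l+1})\ge1/P .
\]
By downward induction on $l$,
\[
\mathbb{P}(X_l\notin I\text{ for all }l\in[k])\le(1-1/P)^k\le\e/4 .
\]
Apply this to the arcs $[h\e,(h+1)\e]$ with $0\le h<\lceil1/\e\rceil$. There are at most $2/\e$ of them, and every closed arc of length $2\e$ contains one of them. Call $m$ \emph{good for $\theta$} if $\{X_l(m,\theta):l\in[k]\}$ meets every closed arc of length $2\e$. We have shown that this happens with probability at least $1/2$. Hence, if $m^1,\dots,m^M$ are independent copies of $m$,
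\begin{equation}\label{eq:fixed}
\mathbb{P}(\text{no }m^c\text{ is good for }\theta)\le2^{-M}.
\end{equation}

It remains to pass from a fixed $\theta$ to all of $\Theta$. The set $\Theta$ lies in a torus of dimension $k+dk(k+1)/2\le2dk^2$, which we equip with the maximum metric $\rho$. For every $m$ and $l$,
\begin{equation}\label{eq:Lipschitz}
\|X_l(m,\theta)-X_l(m,\theta')\|\le2dkP\,\rho(\theta,\theta').
\end{equation}
Let $\delta=\e/(2dkP)$. Divide the torus into at most $\lceil1/\delta\rceil^{2dk^2}$ cubes of side at most $\delta$, and choose a point of $\Theta$ in each cube that meets $\Theta$. The resulting net $\Theta_0\subset\Theta$ satisfies
\[
\log\#\Theta_0\lesssim k^2\log(1/\delta)\lesssim\e^{-2}\log^3(1/\e).
\]
Since $M\ge\e^{-5/2}$, we have $2^{-M}\#\Theta_0<1$ for small $\e$. By \eqref{eq:fixed}, there is a realization of $m^1,\dots,m^M$ such that every $\theta'\in\Theta_0$ has a good $m^c$.

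Given $\theta\in\Theta$, choose $\theta'\in\Theta_0$ within distance $\delta$ of it, and let $m^c$ be good for $\theta'$. By \eqref{eq:Lipschitz}, each $X_l(m^c,\theta)$ is within $\e$ of $X_l(m^c,\theta')$. These points therefore meet every closed arc of length $4\e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:labels}]
The functions $u_i$ are continuous and periodic, so $H_1$ and $H_2$ are open and periodic. Let $y$ be uniformly distributed in $[0,1]^d$. Then $\mathbb{P}(u_i(y)\le t)=(2t)^d$ for $0\le t\le1/2$. In particular, the law of $u_i(y)$ has density at most $2d$, and
\[
\dens H_2\le4dN/R\le\e .
\]
Up to a null set, the event $\{u_i(y)\le\kappa\}$ is determined by the binary digits of the coordinates of $y$ with weights $p_i/2,p_i/4,\dots,\kappa p_i$. By \eqref{eq:periods}, these sets of digits are disjoint for distinct $i$. The events are therefore independent, and
\[
\dens H_1=\bigl(1-(2\kappa)^{dM}\bigr)^D\le\e .
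\]
This proves (a).

For the other two claims, observe that if $v$ has size $r_{i'}$ and $i<i'$, where $i\le N$ and $i'\le2N$, then
\begin{equation}\label{eq:small}
|u_i(y\pm v)-u_i(y)|\le\frac{|v|}{p_i}\le\frac1{4R}\qquad(y\in\R^d).
\end{equation}
If in addition $y\notin H_2$, then $u_i(y\pm v)$ and $u_i(y)$ lie strictly on the same side of $2\kappa$. This gives (c).

For (b), since $x\notin H_1$, there is $s$ such that $u_{i(s,c)}(x)\le\kappa$ for all $c\in[M]$. Fix $c$, write $i'=i(s,c)$, and let $v$ have size $r_{i'}$. As $x\notin H_2$, the observation after \eqref{eq:small} applies to every $i<i'$. It shows that $c_{s'}(x+v)=c_{s'}(x)$ for $s'<s$, and that $u_{i(s,c')}(x+v)<2\kappa$ for $c'<c$. On the other hand,
\[
4\kappa\le\frac1{8L^2}\le\frac{|v|}{p_{i'}}\le\frac14,
\]
so $\|v/p_{i'}\|\ge4\kappa$ and $u_{i'}(x+v)\ge4\kappa-\kappa>2\kappa$. Hence $c_s(x+v)=c$.
\end{proof}

\begin{rem}
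The sum structure is used in one place: the same vectors $w_l$ are added to all the points $y_c$, so that $\theta$ does not depend on $c$ in \eqref{eq:phase}. In a general infinite set, the clusters around different points are unrelated, and Lemma \ref{lem:frequencies} gives no information. Thus we do not settle the full conjecture of Erd\H{o}s. For instance, our results do not apply to the single sequence $\{2^{-2^n}\}$, which contains no sum of two sets with at least two points each.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Bourgain} J. Bourgain, \emph{Construction of sets of positive measure not containing an affine image of a given infinite structure}, Israel J. Math. 60 (1987), 333--344.

\bibitem{Eigen} S. J. Eigen, \emph{Putting convergent sequences into measurable sets}, Studia Sci. Math. Hungar. 20 (1985), 411--412.

\bibitem{Erdos} P. Erd\H{o}s, \emph{Problems}, Math. Balkanica 4 (1974), 203--204.

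\bibitem{Falconer} K. J. Falconer, \emph{On a problem of Erd\H{o}s on sequences and measurable sets}, Proc. Amer. Math. Soc. 90 (1984), 77--78.

\bibitem{FLX} D.-J. Feng, C.-K. Lai and Y. Xiong, \emph{Erd\H{o}s similarity problem via bi-Lipschitz embedding}, Int. Math. Res. Not. IMRN (2024).

\bibitem{JLM} Y. Jung, C.-K. Lai and Y. Mooroogen, \emph{Fifty years of the Erd\H{o}s similarity conjecture}, preprint, 2024.

\bibitem{Kolountzakis} M. N. Kolountzakis, \emph{Infinite patterns that can be avoided by measure}, Bull. London Math. Soc. 29 (1997), 415--424.

\bibitem{Geometric} N. Mora Cu\'ellar, A. Iosevich, N. Kulkarni, I. Rojas Aravena and A. Yavicoli, \emph{The Erd\H{o}s similarity conjecture for two-fold sumsets with a geometric summand}, preprint, 2026 (cited from memory).

\bibitem{OpenAI} OpenAI, \emph{The dyadic case of the Erd\H{o}s similarity conjecture}, preprint, September 2026, \texttt{github.com/openai/math}.

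\bibitem{SS} P. Shmerkin and V. Suomala, \emph{New bounds on Cantor maximal operators}, arXiv:2106.14818.

\bibitem{SY} P. Shmerkin and A. Yavicoli, \emph{Full measure universality for Cantor sets}, preprint, 2025.

\bibitem{Svetic} R. E. Svetic, \emph{The Erd\H{o}s similarity problem: a survey}, Real Anal. Exchange 26 (2000/01), 525--539.

\end{thebibliography}

\end{document}
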